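\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\st}{\mathsf t}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\wave}{e^{it\sqrt{-\Delta}}}

\begin{document}
\title[Local smoothing over fractal time sets]{Sharp local smoothing over fractal time sets\\ in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee--Roncal--Zhang--Zhao conjectured the optimal $L^p$--$L^q$ estimates, with no loss of derivatives, for the wave propagator over time sets of bounded $\alpha$-Assouad characteristic, and proved them in a partial range. We prove their conjecture in two space dimensions, in the full range and for every $\alpha$. The main step is a wave envelope estimate at the exponent $2+2\alpha$, which rests on Hochman's inverse theorem for entropy. We also show that control of the quasi-Assouad dimension does not suffice. This disproves the fractal local smoothing conjecture of Beltran--Roos--Rutar--Seeger in every dimension $d\ge2$.
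\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge2$ and $P_j=\beta(2^{-j}|D|)$, where $\beta\in C_c^\infty((1/2,2))$ and $\beta(1)=1$. Given $E\subset[1,2]$, let $E(\delta)$ be any maximal $\delta$-separated subset of $E$. We study the inequality
\begin{equation}\label{ls}
\Big(\sum_{t\in E(2^{-j})}\|\wave P_jf\|_{L^q(\R^d)}^q\Big)^{1/q}\le C2^{sj}\|f\|_p,\qquad j\ge1 .
\end{equation}
For $E=[1,2]$ and $p=q$ this is a discrete form of Sogge's local smoothing problem \cite{So}. Up to an $\epsilon$-loss, that problem was solved for $d=2$ by Guth--Wang--Zhang \cite{GWZ}, and a solution for all $d$ has been announced in \cite{OAI}. For thinner sets, \eqref{ls} arose from the theory of spherical maximal functions with restricted radii \cite{AHRS,RS}. It was taken up as a problem of its own in \cite{Wh,BRRS}; see also the survey \cite{RS2}.

Let $\mathcal N(E,\delta)$ be the least number of open intervals of length $\delta$ covering $E$. The set $E$ has \emph{bounded $\alpha$-Assouad characteristic} if, for some $A$,
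\begin{equation}\label{assouad}
\mathcal N(E\cap I,\delta)\le A(|I|/\delta)^\alpha\quad\text{for all intervals $I$ and all }0<\delta\le|I|.
\end{equation}
Lee--Roncal--Zhang--Zhao \cite{LRZZ} showed that \eqref{ls} can hold for all such sets only if $s\ge s_c(p,q):=\max\{s_1,s_2,s_3\}$, where
\[
s_1=\tfrac{d-1}2+\tfrac1p-\tfrac dq,\qquad s_2=\tfrac{d+1}2\big(\tfrac1p-\tfrac1q\big)+\tfrac\alpha q,\qquad s_3=\tfrac dp-\tfrac{1-\alpha}q-\tfrac{d-1}2 .
\]
The decisive exponents are those with $s_1=s_2$, that is,
\begin{equation}\label{line}
(d-1)\Big(1-\frac1p\Big)=\frac{d-1+2\alpha}q .
\end{equation}

\begin{conj}[{\cite[Conjecture 1.3]{LRZZ}}]\label{conj}
If $E$ satisfies \eqref{assouad} with $0<\alpha\le1$, then \eqref{ls} holds with $s=s_c(p,q)$ on the line \eqref{line} for $2+\frac{2\alpha}{d-1}<q<\infty$.
\end{conj}

\subsection*{Local smoothing in the plane}
For $d=2$ the conjectured range is $q>2+2\alpha$. The $TT^*$ arguments of \cite{BRRS,Wh} give $q>2+4\alpha$. The bilinear method of \cite[Theorem 1.4]{LRZZ} gives $q>(2+8\alpha+4\alpha^2)/(1+2\alpha)$. Combined with \cite{GWZ}, it reaches $q>(2+6\alpha)/(1+\alpha)$ at the cost of a factor $2^{\epsilon j}$; see \cite[Section 3.3]{LRZZ}. For $\alpha<1$ this is short of the conjectured range even with the loss. We obtain the whole range with no loss.

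\begin{thm}\label{main}
Let $d=2$ and $0<\alpha\le1$, and let $E\subset[1,2]$ have bounded $\alpha$-Assouad characteristic.
\begin{itemize}
\item[$(i)$] If $1\le p<q\le\infty$, then \eqref{ls} holds with $s=s_c(p,q)$.
\item[$(ii)$] If $1\le p=q\le\infty$, then \eqref{ls} holds for every $s>s_c(p,p)$.
\end{itemize}
In particular, Conjecture \ref{conj} is true for $d=2$.
\end{thm}

The loss in $(ii)$ is necessary at $p=2+2\alpha$ by \cite[Proposition 4.3]{LRZZ}. We do not decide whether it can be removed for $p>2+2\alpha$, and we do not prove Conjecture \ref{conj} for $d\ge3$.

Theorem \ref{main} is deduced from a fractal version of the wave envelope estimate of \cite{GWZ} (Theorem \ref{env}). Weighted envelope and decoupling estimates for the parabola, based on bilinear inequalities, were obtained by Kim--Ko \cite{KK} and Schippa \cite{Sc}. Our argument uses many directions at once, through a projection inequality for measures on $\R\times E$ (Proposition \ref{entropy}). This is derived from Hochman's inverse theorem \cite{H}. The idea of finding a convolution inside thin tubes and applying an inverse theorem to it comes from Orponen's work on projections \cite{O1,O2}, and the averaging over scales goes back to \cite{HS}. The second new ingredient is a feedback between the envelope estimate and an estimate for light rays, which divides any loss in the exponent by three.

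\subsection*{The role of the Assouad dimension}
Beltran--Roos--Rutar--Seeger \cite{BRRS} proposed a formula for the best exponent for an arbitrary set $E$, in terms of
\[
\nu_E^\sharp(a)=\limsup_{\delta\to0}\frac{\log\sup_{\delta\le|I|\le1}|I|^{-a}\mathcal N(E\cap I,\delta)}{\log(1/\delta)} .
\]
For $2<p=q<\infty$ they conjectured that \eqref{ls} holds whenever $ps>\nu^\sharp_E((d-1)(p/2-1))$, and they proved this for radial $f$. If the upper Minkowski and quasi-Assouad dimensions of $E$ both equal $\alpha$, then $\nu_E^\sharp(a)=\max\{a,\alpha\}$. The conjectured condition is then $s>\alpha/p$ for $2<p\le2+2\alpha/(d-1)$. This turns out to be false.

\begin{thm}\label{counter}
Let $d\ge2$ and $0<\alpha<1$. There is a set $E\subset[1,2]$ with $\dim_ME=\dim_{qA}E=\alpha$ such that, for $2<p=q<\infty$, \eqref{ls} holds only if
\[
s\ge\frac\alpha p+\frac{1-\alpha}8\Big(\frac12-\frac1p\Big).
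\]
\end{thm}

The construction is in the spirit of the example of Orponen--Ren \cite{OR}, which separates Ahlfors regular from almost Ahlfors regular sets in projection theory. For $0<\alpha<1$ it also shows that the constant in Theorem \ref{main}$(ii)$ cannot in general depend polynomially on $A$.

\subsubsection*{Organization}
Section \ref{sec:planar} contains the estimates for lines in the plane. The envelope estimate is proved in Sections \ref{sec:env} and \ref{sec:rays}. We deduce Theorem \ref{main} in Section \ref{sec:main} and prove Theorem \ref{counter} in Section \ref{sec:counter}.

\subsubsection*{Notation}
We fix $\alpha$ and $A$, and put $r=1+\alpha$. Let $\fE$ be the class of subsets of $\R$ satisfying \eqref{assouad}. It is closed under affine maps and under taking subsets. For $\rho\ge1$, a $1$-separated member of $\fE$ is a union of $O(\rho^\alpha)$ sets that are $\rho$-separated. A \emph{cap} is a dyadic subinterval of $[0,1)$. Logarithms are to base $2$. Implicit constants may depend on $\alpha$, $A$ and the exponents $\epsilon,\kappa,\eta,p,q$.

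\section{Broad estimates for lines in the plane}\label{sec:planar}

For a real random variable $X$ we write $X_n=\lfloor2^nX\rfloor$. Shannon entropy and mutual information are denoted by $H$ and $I$, and $H_n(\mu)=H(X_n)$ when $X$ has law $\mu$.

\subsection{An entropy inequality}
We use \cite[Theorem 2.7]{H} in the following averaged form. Given $\epsilon>0$ and $l\in\mathbb N$, there is $c>0$ such that the following holds for all large $m$. Suppose $\mu,\nu$ are probability measures on $[0,1]$ with $H_m(\mu*\nu)<H_m(\mu)+cm$. Then there are disjoint sets $\mathcal I,\mathcal J\subset\{1,\dots,m\}$ with $\#(\mathcal I\cup\mathcal J)>(1-\epsilon)m$ and
\[
H_{i+l}(\mu)-H_i(\mu)\ge(1-2\epsilon)l\ \ (i\in\mathcal I),\qquad H_{i+l}(\nu)-H_i(\nu)\le2\epsilon l\ \ (i\in\mathcal J).
\]

\begin{lem}\label{hoch}
For every $\epsilon>0$ there is $C_\epsilon$ such that the following holds for all large $m$. If $\mu,\nu$ are probability measures on intervals of length one, and $\nu$ is carried by a member of $\fE$, then
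\[
H_m(\nu)\le\alpha H_m(\mu)+\epsilon m+C_\epsilon\big(H_m(\mu*\nu)-H_m(\mu)\big).
\]
\end{lem}

\begin{proof}
Translations change the entropies by $O(1)$, so we may work on $[0,1]$. By \eqref{assouad} we have $H_{i+l}(\nu)-H_i(\nu)\le\alpha l+O(1)\le(\alpha+\epsilon)l$ for all $i$, if $l$ is large. When the inverse theorem applies, summation in $i$ gives $H_m(\mu)\ge\#\mathcal I-O(\epsilon m)$ and $H_m(\nu)\le\alpha\#\mathcal I+O(\epsilon m)$. Since always $H_m(\mu*\nu)\ge H_m(\mu)-O(1)$, the claim follows in this case. Otherwise it is trivial with $C_\epsilon=1/c$.
\end{proof}

Fix $\kappa\in(0,1]$ and $C_0\ge1$. A probability measure $\pi$ on $[-2,2]$ is \emph{$K$-spread} if $\pi(J)\le C_0|J|^\kappa$ for all intervals $J$ with $|J|\ge1/K$.

\begin{prop}\label{entropy}
Let $\epsilon>0$, and let $n$ be large in terms of $\epsilon,\kappa,C_0,\alpha,A$. Let $(X,T)$ be a random point of $[0,1)^2$, with $T$ taking values in a member of $\fE$. If $\pi$ is $2^n$-spread, then
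\[
H(X_n,T_n)\le r\int H\big((X+vT)_n\big)\,d\pi(v)+\epsilon n .
\]
\end{prop}

\begin{proof}
We choose $m$ large in terms of $\epsilon$, then $L$ large in terms of $m$, and finally $n$. Write $Y=X+vT$ and
\[
a_v(k)=\frac1n\sum_{i=0}^{n-1}H(Y_{i+1}\mid Y_i,T_{i-k}).
\]
This is a nondecreasing function of $k\ge0$ with values in $[0,1]$. Take $0=k_0<k_1<\dots<k_L$, independent of $n$, with $k_{i+1}$ large in terms of $k_i$ and $m$. For some $i$, the function $\omega(v)=a_v(k_{i+1})-a_v(k_i)$ satisfies $\int\omega\,d\pi\le1/L$.

Choose a dyadic interval of length $2^{-k_i-m}$ according to $\pi$, and choose $v,v'$ independently from the normalized restriction of $\pi$ to it. The pair $(v,v')$ is symmetric and has marginals $\pi$. Define $k\ge k_i+m$ by $2^{-k-1}<|v-v'|\le2^{-k}$. The symmetric event $G=\{k\le k_{i+1}-m\}$ fails with probability $O(2^{k_i+m}2^{-\kappa(k_{i+1}-m)})\le\epsilon$.

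Fix $(v,v')\in G$ and put $Y'=X+v'T$. For $0\le j\le n-k-m$ let
\[
V_j=(Y_{j+k},T_j),\qquad V_j'=(Y'_{j+k},T_j),\qquad I_j=I(Y_{j+k+m};T_{j+m}\mid V_j).
\]
Expanding $I_j$ in the $m$ new digits of $Y$, we get
\begin{equation}\label{info}
\sum_jI_j\le n\sum_{b=0}^{m-1}\big(a_v(k+b)-a_v(k+b-m)\big)\le mn\,\omega(v).
\end{equation}
Given $V_j$, let $\mu$ and $\nu$ be the conditional laws of $2^{j+k}Y$ and $2^{j+k}(v'-v)T$. Each lives on an interval of length one. By Pinsker's inequality, the conditional law of $(Y_{j+k+m},T_{j+m})$ is on average within $\sqrt{I_j}$, in total variation, of the product of its marginals. This pair determines $Y'_{j+k+m}$ up to $O(1)$ choices, and it takes at most $4^m$ values. Moreover, $V_j$ and $V_j'$ determine each other up to $O(1)$ choices. Therefore
\[
\mathbb E\,H_m(\mu*\nu)\le H(Y'_{j+k+m}\mid V_j')+O(1+m\sqrt{I_j}).
\]
Lemma \ref{hoch} now gives
\begin{align*}
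H(T_{j+m}\mid V_j)\le{}&\alpha H(Y_{j+k+m}\mid V_j)+2\epsilon m+O(C_\epsilon m\sqrt{I_j})\\
&+C_\epsilon\big(H(Y'_{j+k+m}\mid V'_j)-H(Y_{j+k+m}\mid V_j)\big).
\end{align*}
We sum in $j$ and divide by $m$. By the chain rule,
\[
\sum_jH(T_{j+m}\mid V_j)\ge mH(T_n\mid Y_n)-O(m(k+m)),\qquad\sum_jH(Y_{j+k+m}\mid V_j)\le mH(Y_n).
\]
The last term in the preceding inequality is antisymmetric in $(v,v')$, so it has mean zero on $G$. Using \eqref{info}, and $H(T_n\mid Y_n)\le n$ off $G$, we obtain
\[
\int H(T_n\mid Y_n)\,d\pi\le\alpha\int H(Y_n)\,d\pi+O(\epsilon n)+O\big(C_\epsilon n\sqrt{m/L}\big).
\]
Since $H(X_n,T_n)\le H(Y_n)+H(T_n\mid Y_n)+O(1)$, the proof is complete.
\end{proof}

\subsection{Iteration over scales}
The next step follows the scheme used for multilinear Kakeya estimates in \cite{BCT,G}. Its formulation covers both lines and waves.

\begin{prop}\label{multi}
Let $\epsilon>0$, and let $K$ be a power of two, large in terms of $\epsilon,\kappa,C_0,\alpha,A$. Let $\pi$ be $K$-spread and finitely supported. For $v\in\operatorname{supp}\pi$ and $t\in\R$, let $\mu_{v,t}$ be a measure on $\R$ of mass at most $\mathfrak m$, and set
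\[
e_v(x,t;\rho)=\int(1+|x-y|^2/\rho^2)^{-1}\,d\mu_{v,t}(y).
\]
Suppose that
\begin{equation}\label{transport}
e_v(x,t;\rho)\le C_0\,e_v(x+(t-t')v,t';\rho)\quad\text{for }\rho\ge K,\ |t-t'|\le K\rho .
\end{equation}
Then, for every $1$-separated $\cE\in\fE$ and every square $Q$ of side $R\ge1$,
\[
\sum_{(x,t)\in(\mathbb Z\times\cE)\cap Q}\ \prod_ve_v(x,t;1)^{r\pi(v)}\le C_KR^\epsilon\mathfrak m^r .
\]
\end{prop}

\begin{proof}
Assume $\mathfrak m=1$ and call the sum $\Sigma$. Let $Z=(X,T)$ be a random point with law proportional to the summand. Put $\lambda_a=r\int\mathbb E\log e_v(Z;K^a)\,d\pi(v)\le0$. Then $\log\Sigma=H(Z)+\lambda_0$ and $\lambda_0\le\lambda_1$. Let $Z^a$ be the dyadic square of side $K^a$ containing $Z$.

Fix $a\ge1$ and $\rho=K^a$. Condition on $Z^{a+1}$, with lower left corner $(x_0,t_0)$. Let $Y_v$ be $X+v(T-t_0)$ rounded down to $x_0+\rho\mathbb Z$. By \eqref{transport}, $e_v(Z;\rho)\lesssim e_v(Y_v,t_0;\rho)$. Summing over the possible values $y$ of $Y_v$ and using \eqref{transport} again,
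\[
\sum_ye_v(y,t_0;\rho)\lesssim e_v(x_0,t_0;K\rho)\lesssim e_v(Z;K\rho).
\]
Jensen's inequality therefore gives
\[
H(Y_v\mid Z^{a+1})+\mathbb E\log e_v(Z;\rho)\le\mathbb E\log e_v(Z;K\rho)+O(1).
\]
Together with Proposition \ref{entropy}, this yields
\[
H(Z^a\mid Z^{a+1})\le\lambda_{a+1}-\lambda_a+\tfrac\epsilon2\log K+O(1),
\]
where the $O(1)$ term is independent of $K$. Sum over $a\ge1$ with $K^a<R$, and use $H(Z\mid Z^1)=O(\log K)$.
\end{proof}

We also need a version of the broad--narrow dichotomy of \cite{BG}.

\begin{lem}\label{select}
Given $\kappa$ and a power of two $K$, there is a finite set $\Pi$ of probability measures on the caps of length $1/K$ with the following properties. Each $\pi\in\Pi$ gives mass at most $2|\tau|^\kappa$ to every cap $\tau$ with $|\tau|\ge1/K$. If $(a_\tau)$ is a complex additive function of these caps, $a=a_{[0,1)}$, and $|a_\tau|\le|\tau|^\kappa|a|$ for all $\tau$, then
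\[
|a|\le2K\prod_{|\tau|=1/K}|a_\tau|^{\pi(\tau)}\quad\text{for some }\pi\in\Pi .
\]
\end{lem}

\begin{proof}
Assume $a\ne0$. Let $S$ consist of the caps of length $1/K$ with $|a_\tau|\ge|a|/(2K)$. If disjoint caps $\tau_i$ of length at least $1/K$ cover $S$, then $|a|\le\sum|a_{\tau_i}|+|a|/2$. Hence $\sum|\tau_i|^\kappa\ge1/2$. Frostman's lemma on the dyadic tree provides the required measure on $S$. There are only finitely many sets $S$.
\end{proof}

\begin{cor}\label{incidence}
Let $R,\Lambda\ge1$, and let $\mathbb L$ be a finite family of lines $x=x_0-vt$ with $v\in[0,1)$, repetitions allowed. Let $X$ be a $1$-separated subset of a square of side $R$, whose $t$-coordinates lie in a member of $\fE$. Suppose each $z\in X$ is within distance $\Lambda$ of every line in a subfamily $\mathbb L(z)$, where $\#\mathbb L(z)\ge D$. Suppose also that, for each cap $\tau$ with $|\tau|\ge1/R$, the proportion of lines in $\mathbb L(z)$ with $v\in\tau$ is at most $\Lambda|\tau|^\kappa$. Then
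\[
D^r\#X\lesssim\Lambda^{C/\kappa}R^\epsilon(\#\mathbb L)^r .
\]
\end{cor}

\begin{proof}
Take $K$ from Proposition \ref{multi} for the exponent $\kappa/2$. We may assume $R\ge K\Lambda^{2/\kappa}$, since otherwise the bound is trivial. Let $a_\tau(z)$ count the lines of $\mathbb L(z)$ with $v\in\tau$. Choose $\tau$, with $|\tau|\ge1/R$, to maximize $|\tau|^{-\kappa/2}a_\tau(z)$. Then $|\tau|\ge\Lambda^{-2/\kappa}$ and $a_\tau(z)\ge D/\Lambda$, and Lemma \ref{select} applies to the subcaps of $\tau$. Losing a factor $O(\Lambda^{2/\kappa})$, we may assume that $\tau$ and $\pi$ are the same for all $z$.

Shear and dilate in $x$ so that $\tau$ becomes $[0,1)$. Let $\mu_{v,t}$ count the positions at time $t$ of the lines with slope in $[v,v+1/K)$. Then \eqref{transport} holds. Round the points of $X$ to $\mathbb Z\times\cE$, where $\cE$ is a maximal $1$-separated subset of their times. This map is $O(1)$-to-one, and at each rounded point $\prod_ve_v(\cdot\,;1)^{\pi(v)}\gtrsim\Lambda^{-C/\kappa}D$. Now apply Proposition \ref{multi}.
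\end{proof}

\section{Wave envelope estimates over fractal time sets}\label{sec:env}

Let $\mathcal H$ be the class of $h\in C^2(\R)$ with $h(0)=h'(0)=0$ and $1/20\le h''\le1$. All estimates below are uniform in $h\in\mathcal H$ and $\cE\in\fE$. Write $z=(x,t)\in\R^2\times\R$ and $\gamma(s)=(1,s,h(s))$. For a cap $\tau$ with left endpoint $s_\tau$, set
\begin{gather*}
L_\tau z=\big(z\cdot\gamma(s_\tau),\,|\tau|\,z\cdot\gamma'(s_\tau),\,|\tau|^2t\big),\qquad U_{\tau,\rho}=\{z:|L_\tau z|_\infty\le\rho|\tau|^2\},\\
\Gamma_\tau=\{\lambda\gamma(s)+(0,0,\zeta):1\le\lambda\le2,\ s\in3\tau,\ |\zeta|\le|\tau|^2\}.
\end{gather*}
The change of variables $L_\tau$ turns $\tau$ into $[0,1)$ and $\rho$ into $\rho|\tau|^2$. It preserves $\lambda$, and it replaces $h$ by
\[
h_\tau(s)=|\tau|^{-2}\big(h(s_\tau+|\tau|s)-h(s_\tau)-|\tau|s\,h'(s_\tau)\big)\in\mathcal H .
\]
Let $\chi_{\tau,\rho}$ be the $L^1$-normalized indicator of $U_{\tau,\rho}$. The letter $w$ denotes a weight $(1+|\cdot|)^{-N}$ of arbitrarily high order, which may decrease from line to line. Its $L^1$-normalized version adapted to $U_{\tau,\rho}$ is $w_{\tau,\rho}$. We omit the subscript $\tau$ when $\tau=[0,1)$.

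Let $R\ge\rho\ge1$ be powers of $4$. A family $(F_\theta)$ in $L^2(\R^3)$, indexed by the caps of length $R^{-1/2}$, is \emph{admissible} if $\operatorname{supp}\widehat{F_\theta}\subset\Gamma_\theta$. We put $F_\tau=\sum_{\theta\subset\tau}F_\theta$, $F=F_{[0,1)}$, and
\[
S_{\tau,\rho}=\sum_{\tau'\subset\tau,\ |\tau'|=\rho^{-1/2}}|F_{\tau'}|^2,\qquad
\cW_R(F)=R^{\alpha-1}\sum_{|\tau|\ge R^{-1/2}}\int_{\R^3}(S_{\tau,R}*\chi_{\tau,R})^r .
\]

\begin{thm}\label{env}
For every $\eta>0$, every admissible family and every $1$-separated $\cE\in\fE$,
\begin{equation}\tag*{$\mathbf W(\eta)$}
\sum_{t\in\cE}\|F(\cdot,t)\|_{2r}^{2r}\lesssim R^\eta\,\cW_R(F).
\end{equation}
\end{thm}

For $\alpha=1$ this is the envelope estimate of \cite{GWZ}. We prove it together with a companion estimate for light rays. The \emph{ray} $\ell=(s,x_0)\in[0,1)\times\R^2$ is the line
\[
\ell(t)=(x_0-t\mathbf v(s),t),\qquad\mathbf v(s)=(h(s)-sh'(s),\,h'(s)).
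\]
Both $\ell(t)\cdot\gamma(s)$ and $\ell(t)\cdot\gamma'(s)$ are independent of $t$. Let $\mathcal B_\tau$ be the partition of the rays with $s\in\tau$ according to the dyadic cube of side $|\tau|^2$ containing $L_\tau\ell(0)$. Consider the statement that
\begin{equation}\tag*{$\mathbf K(\eta)$}
\delta^{-\alpha}\sum_{t\in\cE}\sum_Q\mu\{\ell:\ell(t)\in Q\times\{t\}\}^r\lesssim\delta^{-\eta}\sum_{|\tau|\ge\delta}|\tau|^{-3\alpha}\sum_{B\in\mathcal B_\tau}\mu(B)^r
\end{equation}
for all dyadic $\delta\le1$, all $\delta$-separated $\cE\in\fE$ in $[0,1]$, and all finite measures $\mu$ on rays. Here $Q$ runs over the dyadic squares of side $\delta$.

\begin{prop}\label{KW}
If $\eta>0$, then $\mathbf K(\eta)$ implies $\mathbf W(\eta')$ for every $\eta'>\eta$.
\end{prop}

\begin{prop}\label{WK}
If $\eta>0$, then $\mathbf W(\eta)$ implies $\mathbf K(\eta')$ for every $\eta'>\eta/3$.
\end{prop}

The estimate $\mathbf W(\eta)$ holds for some finite $\eta$, by the first bound in \eqref{triv} below. The two propositions show that the infimum $\eta_0$ of the valid positive exponents satisfies $\eta_0\le\eta_0/3$. So they prove Theorem \ref{env}.

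\subsection{Proof of Proposition \ref{KW}}
The induction, including the restriction to a thin slice of the cone, is modeled on \cite{GWZ}. We use local constancy and local orthogonality in the standard forms
\begin{align}
|F_\tau|^2&\lesssim|F_\tau|^2*w_{\tau,\rho}&&(|\tau|=\rho^{-1/2}),\label{LC}\\
S_\rho*\chi_\rho&\lesssim S_{\rho'}*w_\rho&&(\rho\le\rho'\le\min\{\rho^2,R\}).\label{LO}
\end{align}
Fix $\epsilon>0$ and powers of $4$ with $K\ll M_1\ll M_2$. Here $K$ comes from Proposition \ref{multi} with $\kappa=\epsilon$. Implicit constants may depend on $K$, but not on $M_1,M_2$. A family is \emph{thin} if the first frequency variable is confined to an interval of length $1/M_2$. Any admissible family is a sum of $O(M_2)$ thin ones, obtained by convolving in $x_1$ with kernels of bounded $L^1$ norm. So it suffices to treat thin families.

Let $\fB(\rho,R)$ be the best constant in
\[
\rho^\alpha\sum_{t\in\cE}\int(S_\rho*\chi_\rho)^r(x,t)\,dx\le\fB(\rho,R)\,\cW_R(F),
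\]
over all $h$, all thin families and all $\rho$-separated $\cE\in\fE$. Since $w\lesssim\chi*w$ and $\fE$ is translation invariant, we may replace $\chi_\rho$ by $w_\rho$ at a bounded cost. Rescaling by $L_\tau$ then gives, for $\rho|\tau|^2\ge1$,
\begin{equation}\label{resc}
\rho^\alpha\sum_{t\in\cE}\int(S_{\tau,\rho}*w_{\tau,\rho})^r\,dx\lesssim\fB(\rho|\tau|^2,R|\tau|^2)\,\cW_R^\tau(F).
\end{equation}
Here $\cW^\tau_R$ is the part of $\cW_R$ coming from the caps contained in $\tau$. Its sum over the caps $\tau$ of a given length is at most $\cW_R$. By \eqref{LC}, we need only bound $\fB(1,R)$.

We claim that
\begin{align}
\fB(\rho,R)&\lesssim\min\{(R/\rho)^C,\ \rho^C\fB(1,R/\rho)\},\label{triv}\\
\fB(\rho,R)&\lesssim M_1^{\eta+\epsilon}\max_{1/M_1\le\sigma\le1}\fB(M_1\rho\sigma^2,R\sigma^2)&&(M_1\le\rho\le R/M_1),\label{step1}\\
\fB(1,R)&\lesssim M_2^{C\epsilon}\max_{1\le\rho\le M_2}\fB(\rho,\rho R/M_2)&&(R\ge M_2).\label{step2}
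\end{align}
Granting these, let $b(N)$ be the supremum of $\fB(\rho,R)$ over $R/\rho=N$. For $N\ge M_2$, use \eqref{step1} if $\rho\ge M_1$, and use \eqref{triv} and \eqref{step2} otherwise. This gives
\[
b(N)\lesssim M_1^{\eta+\epsilon}b(N/M_1)+M_1^CM_2^{C\epsilon}b(N/M_2).
\]
Taking $M_1$ and then $M_2$ large, we get $b(N)\le C_\epsilon N^{\eta+C\epsilon}$ by induction. This proves the proposition.

\begin{proof}[Proof of \eqref{triv}]
We have $S_\rho*\chi_\rho\lesssim(R/\rho)^CS_R*\chi_R$ by Cauchy--Schwarz. Also $\fB(R,R)\lesssim1$, because $\chi_R\lesssim\chi_R*\chi_R$. This gives the first bound, without using thinness. For the second, estimate each term of $S_\rho$ separately by \eqref{LC} and \eqref{resc}.
\end{proof}

\begin{proof}[Proof of \eqref{step1}]
Put $\rho'=M_1\rho\le\rho^2$ and apply \eqref{LO}. Dilate so that $\rho'$ becomes $1$ and $\rho$ becomes $\delta=1/M_1$. For each cap $\theta$ occurring in $S_{\rho'}$, the plank $U_{\theta,\rho'}$ lies within $O(\delta)$ of the ray $(s_\theta,0)$.

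Fix $t_0\in\cE$. Push forward $|F_\theta(z')|^2w(t'-t_0)\,dz'$ by the map sending $z'$ to the ray with parameter $s_\theta$ through $z'$. Let $\mu$ be the sum over $\theta$ of these measures. For $t_0\le t\le t_0+1$, \eqref{LC} gives
\[
S_{\rho'}*w_\rho(x,t)\lesssim\delta^{-2}\int w\big(((x,t)-\ell(t))/\delta\big)\,d\mu(\ell).
\]
So the part of $\delta^\alpha\sum_t\int(S_\rho*\chi_\rho)^r\,dx$ coming from these times is bounded by a constant times the left side of $\mathbf K(\eta)$, with time origin $t_0$.

If a ray with $s\in\tau$ passes through $(x,t_0)+CU_{\tau,1}$, then at time $t'$ it lies in $(x,t_0)+C'(1+|t'-t_0|)U_{\tau,1}$. The points at time $t_0$ of the rays in $B\in\mathcal B_\tau$ form a parallelogram of area $|\tau|^3$. On it we therefore have $|\tau|^{-3}\mu(B)\lesssim S_{\tau,\rho'}*w_{\tau,\rho'}(x,t_0)$. Hence
\[
|\tau|^{-3\alpha}\sum_{B\in\mathcal B_\tau}\mu(B)^r\lesssim\int(S_{\tau,\rho'}*w_{\tau,\rho'})^r(x,t_0)\,dx .
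\]
Cover $\cE$ by intervals $[t_0,t_0+1]$ with $1$-separated left endpoints in $\cE$. Then apply $\mathbf K(\eta)$ and \eqref{resc}.
\end{proof}

\begin{proof}[Proof of \eqref{step2}]
We first show that, for $K^2\le\rho\le\min\{M_2,R\}$, $\pi\in\Pi$ and $1$-separated $\cE\in\fE$,
\begin{equation}\label{broad}
\sum_{t\in\cE}\int\prod_{|\tau|=1/K}|F_\tau|^{2r\pi(\tau)}\,dx\lesssim\rho^\epsilon\,\fB(\rho,R)\,\cW_R(F).
\end{equation}
Let $Q$ be a cube of side $\rho$. Let $\varphi_Q$ be a Schwartz function adapted to $Q$, with $|\varphi_Q|\ge1$ on $Q$ and Fourier support in a ball of radius $O(1/\rho)$ about the origin. Fix $x_1$ and put $g_\tau(x_2,t)=(\varphi_QF_\tau)(x_1,x_2,t)$. By thinness, $\widehat{g_\tau}$ is supported within $O(1/\rho)$ of the graph of $\phi(\xi)=\lambda_0h(\xi/\lambda_0)$, for some $\lambda_0\in[1,2]$. On this support $|\xi-\xi_\tau|\lesssim1/K$, where $\xi_\tau=\lambda_0s_\tau$. Thus
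\[
g_\tau=\int_{|\zeta|\lesssim1/\rho}e^{it\zeta}e^{it\phi(D)}f_{\tau,\zeta}\,d\zeta .
\]
For $v=h'(s_\tau)$, let $\mu_{v,t}$ have density $\rho^{-1}\int|e^{it\phi(D)}f_{\tau,\zeta}|^2\,d\zeta$. Its mass is comparable to $\rho^{-1}\|g_\tau\|_2^2$. Since the frequencies are bounded, $|g_\tau(x',t)|^2\lesssim e_v(x,t;1)$ for $|x-x'|\le1$.

To verify \eqref{transport} at a scale $\rho_1\ge K$, note that evolution from $t'$ to $t$ consists of a translation by $(t-t')v$, a unimodular constant, and the multiplier
\[
m(\xi)=\beta_0(K(\xi-\xi_\tau))\,e^{i(t-t')(\phi(\xi)-\phi(\xi_\tau)-v(\xi-\xi_\tau))},
\]
where $\beta_0$ is a bump function. For $|t-t'|\le K\rho_1$ we have $|m|+|m'|/\rho_1\le C$, with $C$ independent of $K$. By Plancherel's theorem, $m(D)$ is bounded on $L^2$ with the weight $1+|\cdot-x|^2/\rho_1^2$. By duality it is also bounded with the reciprocal weight. This is \eqref{transport}.

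Thinness and Bernstein's inequality in $x_1$ give $\|g_\tau\|_2^2\lesssim\rho^{-1}\|\varphi_QF_\tau\|_{L^2(\R^3)}^2$. By orthogonality, the masses are therefore $O(\rho\inf_QS_\rho*w_\rho)$. Apply Proposition \ref{multi} and integrate in $x_1$. The part of the left side of \eqref{broad} lying in $Q$ is
\[
O\big(\rho^{\epsilon+\alpha+2}\inf_Q(S_\rho*w_\rho)^r\big).
\]
Now sum over $Q$, choosing one time of $\cE$ in each time interval that meets $\cE$. This proves \eqref{broad}.

By Jensen's inequality and translation of $\cE$, it suffices for \eqref{step2} to estimate $\sum_{t\in\cE}\|F(\cdot,t)\|_{2r}^{2r}$. At each $z$, choose a cap $\tau$ with $|\tau|\ge M_2^{-1/2}$ that maximizes $|\tau|^{-\epsilon}|F_\tau(z)|$. Then $|F(z)|\le M_2^\epsilon|F_\tau(z)|$. If $|\tau|\ge KM_2^{-1/2}$, apply Lemma \ref{select} to the subcaps of $\tau$. Otherwise pass to the largest contribution from a subcap of length $M_2^{-1/2}$, which costs a factor $K$.

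For each resulting cap $\tau$, split $\cE$ into $O(|\tau|^{-2\alpha})$ sets that are $|\tau|^{-2}$-separated, and rescale by $L_\tau$. In the first case use \eqref{broad} with $\rho=M_2|\tau|^2$. In the second use \eqref{LC} and \eqref{resc} with $\rho=M_2$. Summing over $\tau$ and $\pi$ gives \eqref{step2}.
\end{proof}

\section{The estimate for light rays}\label{sec:rays}

Throughout this section we assume $\mathbf W(\eta)$ and prove Proposition \ref{WK}.

\subsection{A high--low estimate}
The first lemma uses the high--low method of \cite{GSW}. It is the only place where $\mathbf W(\eta)$ enters.

\begin{lem}\label{highlow}
Let $\epsilon>0$, let $R$ be a large power of $4$, and let $R^\epsilon\le\Lambda\le R^{1/4}$. For each cap $\theta$ of length $R^{-1/2}$, let $Z_\theta\subset\R^3$ be finite. Let $\mathbb T_\theta\subset Z_\theta$ be maximal such that $L_\theta\mathbb T_\theta$ is $1$-separated. Put $\mathfrak n(z,\rho)=\#\{\theta:z\in Z_\theta+U_{\theta,\rho}\}$. Suppose that
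\begin{itemize}
\item[$(a)$] every translate of $L_\theta^{-1}([-\Lambda,\Lambda]\times[-1,1]^2)$ contains at most $\Lambda/\Delta$ points of $\mathbb T_\theta$;
\item[$(b)$] $\sum_{\theta\subset\tau}\#(\mathbb T_\theta\cap(z+U_{\tau,R}))\le W(R^{1/2}|\tau|)^3$ for all $z$ and all $|\tau|\ge R^{-1/2}$.
\end{itemize}
Let $X\subset\R^3$ be $1$-separated, with $t$-coordinates in a member of $\fE$. Suppose that $\mathfrak n(z,R)\ge D\ge1$ and $\mathfrak n(z,\Lambda R)\le R^{-2\epsilon}\Delta D$ for all $z\in X$. Then, with $C$ an absolute constant,
\[
D^{2r}\#X\lesssim\Lambda^CR^{\alpha+\eta+1/2}W^\alpha\sum_\theta\#\mathbb T_\theta .
\]
\end{lem}

\begin{proof}
Take a Schwartz function $\psi\ge0$ on $\R$ with $\operatorname{supp}\widehat\psi\subset[-1,1]$ and $\psi\ge1$ on a large interval about $0$. Set
\[
g(z)=\sum_\theta\sum_{a\in\mathbb T_\theta}(\psi\otimes\psi\otimes\psi)(L_\theta(z-a)).
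\]
Then $g(z')\ge D$ whenever $|z'-z|\le2$ for some $z\in X$. Define $g^0$ by replacing the first factor $\psi$ with its smooth projection to frequencies at most $R^\epsilon/\Lambda$. This projection is $O(R^\epsilon\Lambda^{-1}w(R^\epsilon\,\cdot/\Lambda))$. By $(a)$, each $\theta$ contributes $O(R^\epsilon/\Delta)$ to $g^0(z')$. It contributes only $O(R^{-10})$ unless $z\in Z_\theta+U_{\theta,\Lambda R}$. Hence $|g^0(z')|\le D/2$.

It follows that $D^{2r}\#X\lesssim\sum_{t\in\cE}\|(g-g^0)(\cdot,t)\|_{2r}^{2r}$, where $\cE$ is a maximal $1$-separated subset of the times of $X$. Write $g-g^0$ as a sum of $O(\log\Lambda)$ pieces $g^\lambda$ and their conjugates. In $g^\lambda$, the first factor has frequencies in $[\lambda,2\lambda]$, where $1/\Lambda\lesssim\lambda\lesssim1$. The terms of $g^\lambda(\cdot/\lambda)$ belonging to $\theta$ have frequencies
\[
\lambda'\gamma(s_\theta)+\xi\gamma'(s_\theta)+(0,0,\zeta),\qquad1\le\lambda'\le2,\quad|\xi|\lesssim\Lambda R^{-1/2},\quad|\zeta|\lesssim\Lambda/R .
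\]
By Taylor's formula, they can be grouped into an admissible family at a scale $R'\sim R/\Lambda^2$.

Up to factors $\Lambda^{O(1)}$, the square function $S_{\tau,R'}$ is bounded by $\sum_{\theta\subset\tau}\sum_aw(L_\theta(z-a))$, and the envelopes are comparable to $U_{\tau,R}$. By $(b)$, the averages of this sum over translates of $U_{\tau,R}$ are $O(W)$. Its integral is $O(R^{3/2}\sum_{\theta\subset\tau}\#\mathbb T_\theta)$. Thus
\[
\cW_{R'}\lesssim\Lambda^CR^{\alpha+1/2}W^\alpha\sum_\theta\#\mathbb T_\theta .
\]
Split $\lambda\cE$ into $O(\Lambda)$ sets that are $1$-separated, and apply $\mathbf W(\eta)$.
\end{proof}

\subsection{Passing to the limit}
Suppose $\mathbf K(\eta')$ fails. Then, along a sequence $\delta=2^{-n}\to0$, there are $h,\cE,\mu$ for which the left side is at least $2^{\eta'n}$ times the double sum on the right. We must show that $\eta'\le\eta/3$. We encode the examples by Lipschitz functions of the scales, as Cohen--Pohoata--Zakharov do for point--line incidences \cite{CPZ}.

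At a bounded cost, we may restrict $x_0$ to $[0,1]^2$ and move the rays to the grid $\delta^2\mathbb Z^3$. Discard the atoms of relative mass less than $\delta^{20}$ and pigeonhole the remaining masses. At a cost $O(n^C)$, we may then assume that $\mu$ is counting measure on a set of rays. Call a pair $(\ell,t)$ with $t\in\cE$ a \emph{flag}. For some $D$, the left side of $\mathbf K(\eta')$ is at most $2^{o(n)}\delta^{-\alpha}D^\alpha\#\Omega_0$. Here $\Omega_0$ is the set of flags for which the square containing $\ell(t)$ meets between $D$ and $2D$ rays at time $t$.

Let $\bb=(j,i,k,l)\in[0,3]^4$ satisfy $k\le i+j$ and $l\le k+j$. The \emph{label of type $\bb$} of a flag, with $\ell=(s,x_0)$ and $z=\ell(t)$, is
\[
\big(s_{jn},\ t_{in},\ (z\cdot\gamma'(\bar s))_{kn},\ (z\cdot\gamma(\bar s))_{ln}\big).
\]
Subscripts denote dyadic rounding as in Section \ref{sec:planar}, and $\bar s$ is the left endpoint of the cap specified by $s_{jn}$. Each of the exponents $jn,in,kn,ln$ is rounded down to a multiple of $\lceil n/\log n\rceil$. A \emph{cell} is a level set of a label. Taylor's formula gives the following facts, each up to $2^{o(n)}$ choices.
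\begin{itemize}
\item The label $\bb$ is determined by $(\ell,t_{in})$. It is also determined by the label $\bb'$ if $\bb'\ge\bb$ coordinatewise.
\item If $\bb'\ge\bb$, the label $\bb$ leaves at most $2^{n|\bb'-\bb|_1}$ choices for the label $\bb'$.
\item If $j'\ge j$, the label $(j',i,k,l)$ is equivalent to the label $\bb$ together with $s_{j'n}$.
\end{itemize}

Consider $\ell$, the labels, and all pairs of these as maps on $\Omega_0$. There are $m_0=(\log n)^{O(1)}$ such maps. Put $\lambda=(1+\log\#\Omega_0)^{-m_0}=2^{-o(n)}$. On a subset of proportion at least $\lambda$, the original fiber size of each map is constant up to a factor $2$. From this subset, repeatedly delete any fiber that has shrunk below $\lambda/(2m_0)$ times its original size. At most $\lambda\#\Omega_0/2$ flags are deleted. We obtain a set $\Omega$ with $\#\Omega=2^{-o(n)}\#\Omega_0$, on which the nonempty fibers of each map have equal size up to factors $2^{o(n)}$.

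Choose a flag uniformly from $\Omega$. Along a subsequence, the entropies of these maps divided by $n$ converge uniformly to Lipschitz functions of the parameters. We denote the limits by $\sH$, writing $\sH(\bb)$, $\sH(\ell\mid\bb)$, and so on. By uniformity, a label takes $2^{n\sH(\cdot)+o(n)}$ values on $\Omega$. Likewise, it takes $2^{n\sH(\cdot\mid\cdot)+o(n)}$ values on each nonempty cell of another label. Define
\[
\st(i)=\alpha^{-1}\sH(t_{in}\mid\ell),\qquad\Phi(\bb)=r\,\st(i)-i+k+l-\sH(\bb).
\]
By \eqref{assouad}, $0\le\st'\le1$. The first fact above gives
\begin{gather}
\sH(\ell\mid\bb)=\sH(\ell)+\alpha\st(i)-\sH(\bb),\label{rays}\\
\sH(j,i',k,l)-\sH(j,i,k,l)\ge\alpha(\st(i')-\st(i))\qquad(i'\ge i).\label{time}
\end{gather}
The second fact shows that $\Phi$ is nondecreasing in $l$.

There are at most $\#\Omega_0/D$ cells of type $(0,1,1,1)$, and $\#\Omega_0=2^{n(\sH(\ell)+\alpha\st(1))+o(n)}$. So the left side of $\mathbf K(\eta')$ is at most $2^{n(r\sH(\ell)+\alpha\Phi(0,1,1,1))+o(n)}$. For $0\le j\le1$, counting the rays in the cells of type $(j,0,j,2j)$ shows that the double sum on the right is at least $2^{n(r\sH(\ell)+\alpha\Phi(j,0,j,2j))-o(n)}$. Therefore
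\[
\eta'\le\alpha(\sM(1)-\sM(0)),\qquad\text{where}\quad\sM(i)=\max_{0\le j\le1-i}\Phi(j,i,i+j,i+2j).
\]
The function $\sM$ is Lipschitz, and $\alpha/(1+2\alpha)\le1/3$. It therefore suffices to prove
\begin{equation}\label{goal}
\sM'(i)\le\frac\eta{1+2\alpha}\quad\text{for almost every }i\in(0,1).
\end{equation}

\begin{lem}\label{move}
Let $\bb=(j,i,i+j,l)$ and $\bb'=(j,i+m,i+j+m,l)$, where $j\le2$, $m>0$ and $i+m\le1$. Suppose that, for some $\kappa>0$, we have $\sH(s_{(j+x)n}\mid\bb')\ge\kappa x$ for $0\le x\le1$. Then
\[
\sH(\bb')-\sH(\bb)\ge r(\st(i+m)-\st(i)),\quad\text{that is,}\quad\Phi(\bb')\le\Phi(\bb).
\]
\end{lem}

\begin{proof}
Fix a cell of type $\bb$ and project by $z\mapsto(z\cdot\gamma'(\bar s),t)$. The rays become lines with slope parameter $h'(s)-h'(\bar s)$. Rescale so that these slopes lie in $[0,1)$ and the subcells of type $\bb'$ become unit squares, up to factors $2^{o(n)}$. By uniformity, Corollary \ref{incidence} applies with $\Lambda=2^{o(n)}$ and $R=2^{mn+o(n)}$. It gives
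\[
\sH(\bb'\mid\bb)+r\sH(\ell\mid\bb')\le r\sH(\ell\mid\bb).
\]
Now use \eqref{rays}.
\end{proof}

\subsection{Proof of \eqref{goal}}
Fix a point $i\in(0,1)$ at which $\sM$ and $\st$ are differentiable, and fix $j$ attaining $\sM(i)$. Write
\[
\langle J,a,b,c\rangle=(j+J,\ i-a,\ i+j-b,\ i+2j-c),\qquad\sigma(J)=\sH(s_{(j+J)n}\mid\langle0,0,0,0\rangle).
\]
We have $\sH\langle0,0,0,0\rangle=\sH\langle J,0,0,0\rangle-\sigma(J)$. So, for small $J>0$, \eqref{time} gives
\begin{equation}\label{start}
\sM(i)\le\Phi\langle J,J,0,0\rangle+\sigma(J)-J+\st(i)-\st(i-J).
\end{equation}
If $\sigma$ vanishes near $0$, then $\sM(i)\le\Phi\langle J,J,0,-J\rangle\le\sM(i-J)$. In this case $\sM'(i)\le0$.

Otherwise there are arbitrarily small $J>0$ with $\sigma'(J)>0$. For such $J$, monotonicity gives $\kappa>0$ with $\sigma(J+x)-\sigma(J)\ge\kappa x$ for $0\le x\le1$. Conditioning on less information increases entropy. Hence the hypothesis of Lemma \ref{move} holds for every type $\bb'=\langle J,a,b,c\rangle$ with $a,b,c\ge0$.

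Fix an integer $N>4$, take such a $J$ small in terms of $N$ and $i$, and put $m=J/N$. Below, $o(J)$ refers to $J\to0$ with $N$ fixed. For $0\le\nu\le N^2$, define
\begin{gather*}
\mathbf p_\nu=\langle0,\nu m,\nu m,\nu m\rangle,\qquad\bc_\nu=\langle J,2J+\nu m,J+\nu m,\nu m\rangle,\\
\bc'_\nu=\langle J,2J+\nu m,J+\nu m,(\nu+1)m\rangle,\qquad d_\nu=m-\sH(\bc_\nu\mid\bc'_\nu).
\end{gather*}
The cells of these three types play the roles of the points, the planks and the thickened planks of Lemma \ref{highlow}. Lemma \ref{move} gives
\begin{equation}\label{chain}
\Phi\langle J,J,0,0\rangle\le\Phi(\bc_0),\qquad\Phi(\bc_\nu)=\Phi(\bc'_\nu)+d_\nu\le\Phi(\bc_{\nu+1})+d_\nu .
\end{equation}

Return to a finite $n$. Let $\tau_0$ and $\theta$ denote caps of generations $jn$ and $(j+J)n$, rounded as above. Let $Z_\theta$ be the set of points $\ell(t)$ of the flags in $\Omega$ with $s\in\theta$. Put $\Lambda=2^{mn}$ and $\rho_\nu=\Lambda^\nu\rho_0$, where $\rho_0=2^{-(i-2J)n+o(n)}$. We choose the $o(n)$ term so that, for every $\nu$, the points of any two flags in a cell of type $\mathbf p_\nu$ differ by an element of $U_{\theta,\rho_\nu}$, for all $\theta$ in the cap $\tau_0$ of that cell. For a flag with $s\in\tau_0$, set
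\[
\mathfrak n_\nu=\#\{\theta\subset\tau_0:\ell(t)\in Z_\theta+U_{\theta,\rho_\nu}\}.
\]
Pigeonhole and pass to a subsequence. We find $\Omega'\subset\Omega$, of proportion $2^{-o(n)}$, on which $\mathfrak n_\nu=2^{\sigma_\nu n+o(n)}$ for all $\nu\le N^2$. By the choice of $\rho_0$,
\begin{equation}\label{dirs}
\sH(s_{(j+J)n}\mid\mathbf p_\nu)\le\sigma_\nu\le J .
\end{equation}
In particular, $\sigma(J)\le\sigma_0$.

Let $\nu$ be the first index below $N^2$ with $\sigma_{\nu+1}<\sigma_\nu+d_\nu$, and let $\nu=N^2$ if there is none. Then $d_0+\dots+d_{\nu-1}\le\sigma_\nu-\sigma_0$. Put $a=2J+\nu m$ and $\omega=\sM(i-a)-\Phi(\bc_\nu)\ge0$. By \eqref{start} and \eqref{chain},
\begin{equation}\label{key}
\sM(i)-\sM(i-a)\le\sigma_\nu-(1-\st'(i))J-\omega+o(J).
\end{equation}
If $\nu=N^2$, then $a\ge NJ$, and the right side is at most $a/N+o(J)$.

Suppose that $\nu<N^2$. For each $\tau_0$, apply $L_{\tau_0}$ and dilate so that $U_{\theta,\rho_\nu}$ becomes a plank at scale $R=(|\tau_0|/|\theta|)^2=2^{2Jn+o(n)}$. Cells of type $\mathbf p_\nu$ become unit cubes, up to factors $2^{o(n)}$. Let $X$ be a maximal $1$-separated subset of the points of the flags of $\Omega'$ with $s\in\tau_0$. We check the hypotheses of Lemma \ref{highlow}.

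By uniformity, $(a)$ holds with $\Delta=2^{d_\nu n-o(n)}$. The envelopes in $(b)$ correspond to the types $\mathbf u=\langle J',a,a-J',a-2J'\rangle$ with $0\le J'\le J$, and
\[
\sH(\bc_\nu\mid\mathbf u)-3(J-J')=\Phi(\mathbf u)-\Phi(\bc_\nu)\le\omega .
\]
So $(b)$ holds with $W=2^{\omega n+o(n)}$. The conditions on $X$ hold with $D=2^{\sigma_\nu n-o(n)}$ and a small $\epsilon$, by the choice of $\nu$.

Summed over $\tau_0$, the sets $X$ have at least $2^{n\sH(\mathbf p_\nu)-o(n)}$ points, and the sets $\mathbb T_\theta$ have at most $2^{n\sH(\bc_\nu)+o(n)}$ points. The lemma therefore yields
\begin{equation}\label{upper}
2r\sigma_\nu+\sH(\mathbf p_\nu)\le(1+2\alpha+2\eta)J+\alpha\omega+\sH(\bc_\nu)+Cm .
\end{equation}
For a lower bound on $\sH(\mathbf p_\nu)$, pass from $\bc_\nu$ to $\langle J,J+\nu m,\nu m,\nu m\rangle$ by Lemma \ref{move}. Then pass to $\langle J,\nu m,\nu m,\nu m\rangle$ by \eqref{time}, and finally to $\mathbf p_\nu$ by \eqref{dirs}. This gives
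\[
\sH(\mathbf p_\nu)\ge\sH(\bc_\nu)+(r+\alpha)\st'(i)J-\sigma_\nu-o(J).
\]
Since $2r-1=r+\alpha=1+2\alpha$, comparison with \eqref{upper} shows that
\[
(1+2\alpha)\big(\sigma_\nu-(1-\st'(i))J\big)\le2\eta J+\alpha\omega+Cm+o(J).
\]
Insert this in \eqref{key}. In both cases we have found $a\in[2J,(N+2)J]$ with
\[
\sM(i)-\sM(i-a)\le\Big(\frac\eta{1+2\alpha}+\frac CN\Big)a+o(J).
\]
Letting $J\to0$ and then $N\to\infty$ proves \eqref{goal}. This completes the proofs of Proposition \ref{WK} and Theorem \ref{env}. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Removing the $\epsilon$-loss}
Let $h$ be the function $\sqrt{1+s^2}-1$ or one of its rescalings $h_\tau$. These functions have uniformly bounded derivatives on compact intervals, and on $[-1,2]$ they agree with members of $\mathcal H$. Let $a$ be a smooth function with compact support in $\{1<\xi_1<2,\ 0<\xi_2/\xi_1<1\}$. Let $T_t$ be the operator with multiplier $a(\xi)e^{it\xi_1h(\xi_2/\xi_1)}$. Its kernel satisfies the standard estimate
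\begin{equation}\label{kernel}
|K_t(x)|\lesssim_N(1+|t|)^{-1/2}\big(1+\operatorname{dist}(x,\Sigma_t)\big)^{-N},
\end{equation}
where $\Sigma_t$ is an arc of the curve $-t\mathbf v(s)$, of length $O(|t|)$. The same holds for symbols supported in any fixed compact subset of $\{\xi_1>0\}$.

\begin{prop}\label{removal}
Let $R\ge1$, and let $\cE\in\fE$ be a $1$-separated subset of $[-2R,2R]$. Let $X$ be a set of $N$ pairs $(Q,t)$, where $Q$ is a lattice unit square and $t\in\cE$. Then, for every $\epsilon>0$,
\[
\sum_{(Q,t)\in X}\sup_Q|T_tf|^{2r}\lesssim\min\{N,R\}^\epsilon R^\alpha\|f\|_\infty^{2\alpha}\|f\|_2^2 .
\]
\end{prop}

\begin{proof}
We may assume that $\|f\|_\infty=1$, that $N\ge2$, and that $R$ is a power of $4$. Let $\rho\le R$ be a power of $4$. Decompose $f$ into pieces $f_\theta$ by a smooth partition of unity in $\xi_2/\xi_1$, subordinate to the intervals $2\theta$ with $|\theta|=\rho^{-1/2}$. Let $\varphi$ be a Schwartz function on $\R^3$, with $|\varphi|\ge1$ on $B(0,10)$ and Fourier support in a small ball about the origin. For points $z_i$ with $|t_i|\le2R$, put $\varphi_i=\varphi((\cdot-z_i)/\rho)$. The family $F_\theta=\varphi_iT_tf_\theta$ is admissible at scale $\rho$.

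We claim that $S_{\tau,\rho}*\chi_{\tau,\rho}\lesssim R/\rho$. It suffices to bound the average of $\sum_{\theta\subset\tau}|T_tf_\theta|^2$ over a time slice of any translate of $U_{\tau,\rho}$ by $O(1+|t|/\rho)$. By rescaling, we may take $\tau=[0,1)$. By local orthogonality, it is then enough to bound the averages of $|T_tf|^2$ over discs of radius $\rho$, with a slightly larger symbol. Split $f$ according to whether the distance to the relevant translate of $-\Sigma_t$ is $O(\rho)$. The near part lives on a set of area $O(\rho(\rho+|t|))$ and is handled by Plancherel's theorem. By \eqref{kernel}, the far part contributes $O((1+|t|)^{1/2}/\rho)$ pointwise. This proves the claim.

Theorem \ref{env} and Bernstein's inequality now give, for any $\epsilon'>0$,
\begin{equation}\label{local}
\sum_{t\in\cE}\sum_Q\sup_Q|\varphi_iT_tf|^{2r}\lesssim\rho^{\epsilon'}R^\alpha\cdot\rho^{-1}\sum_\theta\|\varphi_iT_tf_\theta\|_{L^2(\R^3)}^2 .
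\end{equation}
Take $\rho=R$ and sum over $z_i\in R\mathbb Z^2\times\{0\}$. This proves the bound with $R^\epsilon$.

For the bound with $N^\epsilon$ we use Tao's sparse covering argument \cite{T}. Identify $X$ with the set of centers of its squares. Fix $L>2/\epsilon$ and $\rho_0=1$, and let $\rho_{k+1}$ be the least power of $4$ exceeding $(10N\rho_k)^4$. Then $\rho_L\le N^{C_L}$. If $\rho_L>R$, the bound already proved suffices. So assume $\rho_L\le R$. Every $z\in X$ belongs to one of the sets
\[
X^k=\{z\in X:\#(X\cap B(z,\rho_{k+1}))\le N^{1/L}\#(X\cap B(z,\rho_k))\},\qquad0\le k<L .
\]
Fix $k$, put $\rho=\rho_k$, and let $\{z_i\}$ be a maximal $3\rho$-separated subset of $X^k$. Any ball of radius $\rho_{k+1}/4$ contains at most $N^{1/L}$ of the $z_i$. Indeed, among these centers take the one whose $\rho$-ball contains the fewest points of $X$. Its $\rho_{k+1}$-ball contains all their disjoint $\rho$-balls.

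Let $A_ig=\varphi_iT_tg$, as an operator from $L^2(\R^2)$ to $L^2(\R^3)$. By Plancherel's theorem, and by \eqref{kernel} with the Hilbert--Schmidt bound,
\[
\|A_iA_{i'}^*\|\lesssim\min\{\rho,\ \rho^3|z_i-z_{i'}|^{-1/2}\}.
\]
Schur's test gives $\sum_i\|A_ig\|_2^2\lesssim\rho N^{1/L}\|g\|_2^2$. Apply this to each $f_\theta$, and sum \eqref{local} over $i$ and $k$ with $\epsilon'=\epsilon/(2C_L)$.
\end{proof}

Let $f$ be the indicator of a set of finite measure. Apply Proposition \ref{removal} to the squares on which $|T_tf|$ exceeds a given level. For every $q>2r$, this gives a restricted weak type $(2r,q)$ bound of size $R^{\alpha/2r}=R^{1/2-1/2r}$. By \eqref{kernel}, the $L^\infty$ operator norm is $O(R^{1/2})$. Real interpolation yields
\begin{equation}\label{offdiag}
\|T_tf\|_{L^q(\R^2\times\cE)}\lesssim R^{1/2-1/p}\|f\|_p,\qquad2r<p<q<\infty ,
\end{equation}
where $\cE$ carries counting measure.

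The bound with $R^\epsilon$ gives restricted type $(2r,2r)$ with constant $R^{\alpha/2r+\epsilon}$. After a finite decomposition, rotations and a dilation, this is the restricted type version of \eqref{ls} for $p=q=2r$ and $s>s_c$. Plancherel's theorem and the kernel estimate give \eqref{ls} with $s=s_c$ at
\begin{equation}\label{corners}
(p,q)=(1,1),\quad(2,2),\quad(\infty,\infty),\quad(1,\infty).
\end{equation}
Interpolation proves Theorem \ref{main}$(ii)$.

\subsection{The critical line}
We now follow the bilinear scheme of \cite{L,LRZZ}, with \eqref{offdiag} as the new input. Put $\cE=E(2^{-j})$ and
\[
e(p,q)=1-\frac1p-\frac{1+2\alpha}q ,
\]
so that \eqref{line} reads $e=0$. Let $2^{-j/2}\le\theta\le\theta_0$, with $\theta_0$ small. Suppose $\widehat{f_1}$ and $\widehat{f_2}$ are supported where $|\xi|\sim2^j$, in two sectors of aperture $\sim\theta$. Assume that the angular distance between the sectors is $\sim\theta$, or is $O(\theta)$ when $\theta\sim2^{-j/2}$. Consider the estimate
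\begin{equation}\label{bil}
\|\wave f_1\,\wave f_2\|_{L^{q/2}(\R^2\times\cE)}\lesssim\big(2^{js_1(p,q)}\theta^{e(p,q)}\big)^2\|f_1\|_p\|f_2\|_p .
\end{equation}
By \cite[Proposition 3.6]{LRZZ}, it holds for $p=2$ and $q>2(1+4\alpha)/(1+2\alpha)$. This threshold is less than $2+4\alpha$. So we can fix $q_0$ such that \eqref{bil} holds at $(2,q_0)$ and $e(2,q_0)<0$.

The estimate \eqref{bil} also holds whenever $2r<p<q<\infty$. To see this, treat each factor separately. Dilate by $2^j$, rotate, and split the times into $O(\theta^{-2\alpha})$ sets that are $\theta^{-2}$-separated. Then rescale by $(x_1,x_2,t)\mapsto(x_1+t,\theta x_2,\theta^2t)$ and use \eqref{offdiag} with $R\sim2^j\theta^2$. The resulting operator norm is at most a constant times
\[
2^{2j(1/p-1/q)}\,\theta^{1/p-(1+2\alpha)/q}\,(2^j\theta^2)^{1/2-1/p}=2^{js_1}\theta^{e}.
\]

Choose $2r<p_1<q_1$ close to $2r$. Then $e(p_1,q_1)>0$. Bilinear interpolation gives \eqref{bil} on the segment joining $(1/2,1/q_0)$ to $(1/p_1,1/q_1)$. This segment crosses $e=0$ at a point $(1/p_*,1/q_*)$, and $q_*\to2r$ as $q_1\to2r$. Near the crossing we have $2\le p<q$. We also have $1/p+1/q>1/2$ there, since $1/p_*+1/q_*=1-2\alpha/q_*$ and $q_*>2r\ge4\alpha$.

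After a finite angular decomposition, a Whitney decomposition writes $(\wave P_jf)^2$ as $\sum_\theta B_\theta(f,f)$. Here $\theta$ is dyadic, and $B_\theta$ is a sum of products as in \eqref{bil}. When $2\le p\le q$ and $1/p+1/q\ge1/2$, a uniform bound for the individual products implies the same bound for $B_\theta$; see \cite[Lemma 2.7]{LRZZ}. Thus $B_\theta$ has norm $O(2^{2js_1}\theta^{2e})$ at points of the segment on both sides of the crossing.

Bourgain's summation lemma, in the bilinear form \cite[Lemma 2.6]{L}, says that such bounds with powers of $\theta$ of opposite signs give a restricted weak type bound for the sum at the point where the power vanishes. Hence \eqref{ls} holds in the restricted weak type sense at $(p_*,q_*)$, with $s=s_1$. Real interpolation with $(1,\infty)$ gives the strong bound on \eqref{line} for $q>q_*$, and therefore for all $q>2r$.

Finally, $s_c$ is affine on each of three triangles in the $(1/p,1/q)$-plane. Their vertices are $(1/2r,1/2r)$ and the points corresponding to \eqref{corners}. Every point with $p<q$ is a convex combination, within one triangle, of points from \eqref{corners} and points of \eqref{line} with $q>2r$. Interpolation completes the proof of Theorem \ref{main}$(i)$. \qed

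\section{Sharpness of the hypothesis on the time set}\label{sec:counter}

We now prove Theorem \ref{counter}. For large $n$, let
\[
M=2^n,\qquad Y=\lfloor M^\alpha\rfloor,\qquad L=\lfloor M^{(1-\alpha)/2}\rfloor,\qquad D=YL,
\]
so that $DL\le M$. With integer digits, define
\[
E_n=\Big\{1+D^{-1}\sum_{\sqrt n\le k<4n}t_kM^{-k}:0\le t_k<Y\Big\},\qquad E=\bigcup_{n\ge n_0}E_n .
\]
Counting digits gives $\mathcal N(E_n\cap I,\rho)\lesssim M^2(|I|/\rho)^\alpha$ for $\rho\le|I|$. Also $E_n\subset[1,1+M^{-\sqrt n}]$. Fix $\epsilon>0$ and let $\rho$ be small. The sets $E_n$ with $2^n>\rho^{-\epsilon}$ lie in $[1,1+\rho]$, and there are $O(\log(1/\rho))$ others. Hence
\[
\mathcal N(E\cap I,\rho)\lesssim_\epsilon\rho^{-3\epsilon}(|I|/\rho)^\alpha ,
\]
which gives $\dim_{qA}E\le\alpha$. Put $\delta=M^{-n}$ and $2^j=\delta^{-4}$. The set $E_n$ is $2^{-j}$-separated and has $2^{j(\alpha-o(1))}$ elements. Thus $\dim_ME=\dim_{qA}E=\alpha$, and we may choose $E(2^{-j})\supset E_n$.

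Consider the $N=(DL)^n$ pairs
\[
a=\sum_{k=1}^na_kM^{-k},\qquad b=D\sum_{k=1}^nb_kM^{-k},\qquad0\le a_k<D,\quad0\le b_k<L .
\]
The numbers $a+b$ have digits $a_k+Db_k<M$, so they are distinct multiples of $\delta$. For $t\in E_n$, on the other hand,
\[
a+b-tb=a-\sum_{k,l}t_kb_lM^{-k-l}.
\]
The coefficient of each power of $M^{-1}$ is an integer of size $O(nD)$. The powers beyond the $n$th contribute $O(\delta)$. So the $N$ numbers $a+b-tb$ lie in at most $(CnD)^n$ intervals of length $\delta$.

Let $\phi$ be a Schwartz function on $\R^d$ with compact Fourier support and $|\phi|\ge1$ on a large ball about the origin. Put $\omega_b=(\sqrt{1-b^2/4},\,b/2,0,\dots,0)$ and
\[
f_{a,b}(x)=e^{i2^j\omega_b\cdot x}\,\phi\Big(x_1,\ \frac{x_2-(a+b)/2}\delta,\ x_3,\dots,x_d\Big).
\]
For $|\xi|\lesssim1/\delta$ we have $|2^j\omega_b+\xi|=2^j+\omega_b\cdot\xi+O(\delta^2)$. It follows that
\[
|\wave P_jf_{a,b}(x)|=|f_{a,b}(x+t\omega_b)|+O(\delta^2).
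\]
This is $\gtrsim1$ when $|x_2-(a+b-tb)/2|\le\delta$ and the other coordinates lie in $[0,1]$.

Let $f=\sum\pm f_{a,b}$, with independent random signs. Since the numbers $a+b$ are $\delta$-separated, Khintchine's inequality gives $\mathbb E\|f\|_p^p\lesssim N\delta$. For $t\in E_n$, Khintchine's and H\"older's inequalities give
\[
\mathbb E\|\wave P_jf\|_p^p\gtrsim N\delta\Big(\frac N{(CnD)^n}\Big)^{p/2-1}=N\delta\Big(\frac L{Cn}\Big)^{n(p/2-1)} .
\]
Here $(L/Cn)^n=2^{j((1-\alpha)/8-o(1))}$. Summing over $t\in E_n$ and letting $n\to\infty$, we see that \eqref{ls} forces
\[
ps\ge\alpha+\frac{1-\alpha}8\Big(\frac p2-1\Big).
\]
This proves Theorem \ref{counter}. Since $E_n$ satisfies \eqref{assouad} with $A=O(M^2)=2^{o(j)}$, the same computation rules out a polynomial dependence on $A$ in Theorem \ref{main}$(ii)$ for $2<p\le2+2\alpha$. \qed

\end{document}
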